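# Fuglede's conjecture holds for Jordan domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Jordan domain in the plane has an orthogonal basis of exponentials if and only if it tiles by translations, and that it then tiles by a lattice. No convexity or boundary regularity is assumed. The result extends to every bounded connected open planar set with locally connected closure, and somewhat further. The main tool is a new necessary condition for spectrality that involves three translates of the set. We also show that both directions of the conjecture fail for connected polyhedral domains in $\mathbb R^3$.

## 1. Introduction

Write $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. A bounded set $\Omega\subset\mathbb R^d$ of positive measure is *spectral* if $\{e_\lambda\}_{\lambda\in\Lambda}$ is an orthogonal basis of $L^2(\Omega)$ for some set $\Lambda$, called a *spectrum*. It is a *tile* if $\sum_{t\in T}1_\Omega(x-t)=1$ a.e. for some set $T$. Fuglede [F] conjectured that the two properties are equivalent. He proved that $\Omega$ tiles by a lattice if and only if the dual lattice is a spectrum.

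### Previous results

* **Convex sets.** Iosevich, Katz and Tao [IKT] proved the conjecture for convex planar domains. Greenfeld and Lev [GL2] proved it for convex polytopes in $\mathbb R^3$. Lev and Matolcsi [LM] proved it for convex bodies in all dimensions.
* **General sets.** Following Tao [T], both directions were disproved in $\mathbb R^3$ [KM, FMM]. Zhang [Z] recently disproved both in $\mathbb R^2$.
* **Non-convex planar sets.** A topological disc that tiles the plane also tiles by a lattice [BN, GN, Ke], and so is spectral. To my knowledge, the converse was known only for special families, such as near-squares [KŁ] and unions of three unit squares [CFKL]. Necessary conditions for spectrality of non-convex polytopes appear in [KP, KLM].
* **Connected sets.** Greenfeld and Kolountzakis [GK] constructed connected spectral non-tiles for $d\ge5$, and connected non-spectral tiles for sufficiently large $d$.

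### New results

A *domain* is a nonempty bounded connected open set. A *continuum* is a nonempty compact connected set. An *edge* of a planar convex body is a maximal nondegenerate segment in its boundary.

Call a planar domain $\Omega$ **tame** if each endpoint of each edge of $\operatorname{conv}\overline\Omega$ lies in arbitrarily small continua $M\subset\overline\Omega$ that meet $\Omega$.

This condition concerns only countably many boundary points. It holds whenever $\overline\Omega$ is locally connected: take for $M$ the closure of a small connected neighbourhood in $\overline\Omega$. Thus all Jordan domains are tame, as are all polygonal and Lipschitz domains, with or without holes. So is every domain with strictly convex hull, however wild its boundary.

**Theorem 1.** *For a tame domain $\Omega\subset\mathbb R^2$ the following are equivalent:*

1. *$\Omega$ is spectral;*
2. *$\Omega$ is a tile;*
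3. *$\Omega$ tiles by a lattice;*
4. *$\Omega$ has a lattice spectrum.*

So convexity in the theorem of [IKT] can be replaced by purely topological and very mild local hypotheses. The implication (1)⇒(2) appears to be new even for simple polygons and for polyominoes. Connectedness cannot be dropped, by [Z]. I do not know whether tameness can be dropped; it is used only in Lemma 4.

The analytic input holds in every dimension.

**Theorem 2.** *Let $\Omega\subset\mathbb R^d$ be a nonempty bounded open set which is spectral or a tile. Then there is a closed set $S$ with $0\in S=-S$ such that*

* **(S1)** *$\Omega\cap(\Omega+t)=\emptyset$ for all $t\in S\setminus\{0\}$;*
* **(S2)** *for all $t\in S$ and $z\in\mathbb R^d$ there is $s\in S$ with $s-t\in S$ and $z\in\overline\Omega+s$.*

*If $\Lambda$ is a spectrum, one can take $S=\operatorname{supp}\sum_{\lambda\in\Lambda}e_\lambda$.*

For this $S$, property (S1) is due to Kolountzakis [Ko]. The new part is (S2). The weak tiling theorem of [LM] covers the complement of $\Omega$ by translates that avoid $\Omega$. Property (S2) covers the complement of *two* translates by translates that avoid both.

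Finally, the dimension in Theorem 1 is optimal.

**Theorem 3.** *For every $d\ge3$ there are domains in $\mathbb R^d$, each the interior of a finite union of convex polytopes, one of which is spectral but not a tile, while the other is a tile but not spectral.*

This lowers the dimension in both results of [GK] to three. Hence, **for domains with locally connected closure, each direction of Fuglede's conjecture holds exactly when $d\le2$.**

## 2. Proof of Theorem 2

Put $K=\overline\Omega$.

**Tiles.** Let $T$ be a tiling set and put $S=\overline{T-T}$. The open sets $\Omega+a$, $a\in T$, are disjoint. So $T-T$, and hence $S$, misses the open set $(\Omega-\Omega)\setminus\{0\}$. This is (S1).

The set $T$ is uniformly discrete, so $K+T$ is closed. It has full measure, so it equals $\mathbb R^d$. Given $t=a-b\in T-T$ and $z$, choose $c\in T$ with $z+b\in K+c$. Then $s=c-b$ satisfies (S2). For general $t\in S$ we pass to a limit, using that $s$ lies in the compact set $z-K$.

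**Spectral sets.** A spectrum $\Lambda$ is uniformly discrete, so
$$\sigma=|\Omega|^{-1}\sum_{\lambda\in\Lambda}e_\lambda$$
is a distribution. Its support $S$ is symmetric, since $\sigma(-x)=\overline{\sigma(x)}$. For compactly supported $g\in L^2$ we have
$$\sigma*g=|\Omega|^{-1}\sum_\lambda\widehat g(\lambda)e_\lambda .\tag{1}$$

The set $\Lambda$ is a spectrum for every translate $\Omega+u$. Hence, if $(c_\lambda)\in\ell^2$, the series $F=\sum c_\lambda e_\lambda$ converges in $L^2(\Omega+u)$ for every $u$, and thus in $L^2_{\rm loc}$. The function $g=F1_{\Omega+u}$ has $\widehat g(\lambda)=|\Omega|c_\lambda$, so (1) gives
$$F=\sigma*(F1_{\Omega+u})\qquad\text{for every }u\in\mathbb R^d.\tag{2}$$

Let $\varphi_\varepsilon$ be a smooth approximate identity supported in the closed ball $B_\varepsilon$ about $0$. Put $F_\varepsilon=\sigma*\varphi_\varepsilon$. Its coefficients in (1) are square summable, $\operatorname{supp}F_\varepsilon\subset S+B_\varepsilon$, and $F_\varepsilon\to\sigma$.

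Fix $y\in\Omega$. For small $\varepsilon$, the function $\varphi_\varepsilon$ is supported in $\Omega-y$, and (1) is its orthogonal expansion there. So $F_\varepsilon=\varphi_\varepsilon$ on $\Omega-y$. Letting $\varepsilon\to0$ and varying $y$, we get $\sigma=\delta_0$ on $\Omega-\Omega$. This proves $0\in S$ and (S1).

Now let $t\in S$ and $z\in\mathbb R^d$. By (2) with $u=-z$,
$$\operatorname{supp}F_\varepsilon\subset S+\big((S+B_\varepsilon)\cap(K-z)\big).$$
Since $-t\in\operatorname{supp}\sigma$ and $F_\varepsilon\to\sigma$, we have $\operatorname{dist}(-t,\operatorname{supp}F_\varepsilon)\to0$. By compactness of $K-z$, there is $r\in S\cap(K-z)$ with $-t-r\in S$. Then $s=-r$ satisfies (S2). ∎

## 3. Contacts and triads

In Sections 3–5, $\Omega$ is a tame planar domain, $K=\overline\Omega$, and $S$ is as in Theorem 2. The set $S^*=S\setminus\{0\}$ is closed, by (S1). Write $t\wedge s=\det(t,s)$. For $t\in S^*$ put
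$$C_t=K\cap(K+t).$$
An open set that misses $\Omega+t$ also misses $K+t$, so $C_t\subset\partial\Omega$. Also $C_{-t}=C_t-t$.

We use four classical facts of plane topology; see [Ku].

* **(T1)** Suppose a continuum in a closed horizontal strip meets both boundary lines. Then it meets every path in the strip that starts strictly to the left of the whole continuum and ends strictly to its right.
* **(T2)** (Janiszewski.) If the union of two planar continua has connected complement, then their intersection is connected.
* **(T3)** (Unicoherence.) If $X\subset\mathbb R^2$ is closed and connected, then every component of $\mathbb R^2\setminus X$ has connected boundary.
* **(T4)** Let $Q$ be a closed polygonal disc. Suppose three pairwise disjoint polygonal paths start on $\partial Q$, otherwise avoid $Q$, and end in rays with distinct directions. Then their starting points have the same cyclic order on $\partial Q$ as these directions.

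**Lemma 4.** *Let $t\neq0$ and $s=\theta t$ with $0<\theta<1$. If $\Omega+s$ misses both $\Omega$ and $\Omega+t$, then $K\cap(K+t)=\emptyset$.*

*Proof.* Rotate so that $t$ points horizontally to the right. Let $a$ be the leftmost of the highest points of $K$. Then $a+s\notin K+t$.

We first find a continuum $M_a\subset\operatorname{conv}K$ that contains $a$, meets $\Omega$, and is such that $M_a+s$ misses $\Omega\cup(K+t)$.

* If $K$ has more than one highest point, then $a$ is an endpoint of an edge. Take a small continuum $M_a\subset K$ given by tameness, and note that $K+s$ misses $\Omega$.
* Otherwise $a+s\notin K$. Take a short segment from $a$ to a point of $\Omega$.

Do the same at the leftmost lowest point of $K$, and join the two continua by an arc in $\Omega$. This gives a continuum $M\subset\operatorname{conv}K$ such that $M+s$ misses $\Omega\cup(K+t)$ and meets both horizontal supporting lines of $K$.

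Suppose $x\in K\cap(K+t)$. Some disc about $x$ misses $M+s$. Start at a point of $\Omega$ near a leftmost point of $K$. Travel in $\Omega$ into this disc, then along a segment in the disc to $\Omega+t$, then in $\Omega+t$ to a point near a rightmost point of $K+t$. This path stays between the two supporting lines and misses $M+s$, contradicting (T1). ∎

**Lemma 5.** *The set $\mathbb R^2\setminus K$ is connected, and $C_t$ is connected for every $t\in S^*$.*

*Proof.* Let $t\in S$ satisfy $K\cap(K+t)\ne\emptyset$; we allow $t=0$. By (T2), it suffices to show that the complement of $X=K\cup(K+t)$ has no bounded component.

Suppose $H$ is one, and take $z\in H$. By (S2) there is $s\in S$ with $s-t\in S$ and $z\in K+s$. Since $z\notin X$, we have $s\ne0,t$. By (S1), the connected set $\Omega+s$ misses $X$. It meets the open set $H$, so it lies in $H$. Therefore
$$K+s\subset\operatorname{conv}X=\operatorname{conv}K+[0,t].$$
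Comparing support functions gives $s\in[0,t]$. This is impossible if $t=0$, and contradicts Lemma 4 otherwise. ∎

Let $\mathcal C=\{t\in S^*:C_t\ne\emptyset\}$, a symmetric set. Borrowing a word from [BN], call $(t,s)$ a **triad** if
$$t,\ s,\ s-t\in S^*,\qquad C_t\cap C_s\ne\emptyset,\qquad t\wedge s>0 .$$

**Lemma 6.** *The set of triads is compact and $\mathcal C\neq\emptyset$. Every $t\in\mathcal C$ is the first entry of some triad and the second entry of some triad.*

*Proof.* Triads form a bounded set. A limit of triads satisfies all the conditions, except that possibly $t\wedge s=0$. In that case $0,t,s$ are distinct and collinear, the corresponding translates of $\Omega$ are disjoint, and their closures have a common point. This contradicts Lemma 4, and proves compactness.

By (S2) with $t=0$, the closed set $K+S^*$ contains $\mathbb R^2\setminus K$. So it contains $\partial K$, and $\mathcal C\neq\emptyset$.

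Let $t\in\mathcal C$, and rotate so that $t$ points horizontally to the right. Let $y_0<y_1$ be the least and greatest heights of points of $K$. Let $A$ be the union of $K$ and a vertical ray going up from a highest point of $K$, and put $B=A+t$. Then $A\cap B=C_t$, so $A\cup B$ is closed and connected. Let $U$ be the component of its complement that contains the open half-strip above height $y_1$ between the two rays.

By (T3), $\partial U$ is connected. It is covered by the closed sets $A$ and $B$, and it meets both. Hence there is a point $x\in\partial U\cap C_t$.

The set $U$ has no point below height $y_0$. Otherwise it would contain a simple polygonal line that comes down vertically between the two rays and ends in a downward vertical ray. Such a line separates the two rays, whereas $A\cup B$ is connected.

Let $z\in U$. By (S2), $z\in K+s$ for some $s$ with $s,s-t\in S^*$. Suppose $t\wedge s<0$. Then $\Omega+s$ lies below height $y_1$, so it misses $A\cup B$. It meets $U$, so it lies in $U$. But it has points below height $y_0$, a contradiction. Thus $U$ is contained in the closed set
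$$K+\{s:\ s,\,s-t\in S^*,\ t\wedge s\ge0\}.$$
So $x\in K+s$ for some such $s$. Lemma 4 again excludes $t\wedge s=0$, and $(t,s)$ is a triad.

Finally, apply this to $-t$ to get a triad $(-t,r)$. Translating the three sets by $t$ shows that $(r+t,t)$ is a triad. ∎

## 4. A triad whose negative is a triad

**Proposition 7.** *There is a triad $(t,s)$ with $C_{-t}\cap C_{-s}\ne\emptyset$.*

For a Jordan domain the idea is as follows. The sets $C_t$ are arcs of the boundary. In a triad, $C_s$ begins where $C_t$ ends. If the proposition failed, then $C_{-s}$ would always begin a definite distance after $C_{-t}$ ends. This is incompatible with the symmetry $t\mapsto-t$. To handle general boundaries, we measure positions on an inner polygon.

*Proof.* Suppose there is no such triad. By compactness there is $\varepsilon>0$ such that every triad $(t,s)$ has these two properties:

* **(A)** No point of $K$ is within distance $2\varepsilon$ of both $K-t$ and $K-s$.
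* **(B)** For each of the four choices of signs, there is a unit vector $e$ with $e\cdot(\pm t)\le-2\varepsilon$ and $e\cdot(\pm s)\le-2\varepsilon$.

For (B), take $e$ opposite to the bisector of the two vectors.

Choose a closed polygonal disc $Q\subset\Omega$ such that every point of $K$ is at distance less than $\varepsilon$ from $Q$. For example, thicken a polygonal tree in $\Omega$ through a fine finite net. Translating $\Omega$ does not affect the properties of $S$, so we may assume $0\in\operatorname{int}Q$.

Let $\gamma:\mathbb R\to\partial Q$ be the counterclockwise arclength parametrization, with period $\ell$. Let $\alpha(\xi)$ be a continuous argument of $\gamma(\xi)$, so that $\alpha(\xi+\ell)=\alpha(\xi)+2\pi$.

**Step 1: bridges.** For $t\in\mathcal C$, a *$t$-bridge* is a segment $[u,p]$ of length less than $\varepsilon$ with $p\in\Omega+t$ and $[u,p]\cap Q=\{u\}$. Its *foot* is the point $u\in\partial Q$.

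Let $x\in C_t$ and let $u$ be a point of $Q$ nearest to $x$. Then $0<|x-u|<\varepsilon$, and $[u,p]$ is a $t$-bridge for every $p\in\Omega+t$ close enough to $x$. So $t$-bridges exist. Moreover, for a triad $(t,s)$, some point is the foot of both a $t$-bridge and an $s$-bridge.

Define the half-plane
$$P_t=\{z:\ z\cdot t>\max_{k\in K}k\cdot t\}.$$
It meets $\Omega+t$. Let $Z_t$ be the union of $P_t$, $\Omega+t$ and all $t$-bridges. Then $Z_t$ is connected, and $Z_t\cap Q$ is the set of feet of $t$-bridges.

**Step 2: slits.** For a unit vector $e$, let $w_e\in\partial Q$ maximize $e\cdot z$ on $Q$. Let $\Sigma_e$ be a simple polygonal arc from $0$ to $w_e$ in $\operatorname{int}Q\cup\{w_e\}$, followed by the ray $R_e=w_e+[0,\infty)e$. The argument has a continuous branch on $\mathbb R^2\setminus\Sigma_e$.

Suppose $e\cdot t\le-2\varepsilon$. Since $e\cdot z<e\cdot w_e+\varepsilon$ on $K$, we have
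$$e\cdot z<e\cdot w_e\quad\text{on }\Omega+t\text{ and on every }t\text{-bridge}.\tag{3}$$
Also $R_e$ misses $P_t$, because $z\cdot t$ decreases along $R_e$. Hence $Z_t\cap\Sigma_e=\emptyset$.

By Lemma 6 and (B), such an $e$ exists for every $t\in\mathcal C$. So, for each real argument $\theta$ of $t$, there is a unique continuous branch $\arg_{t,\theta}$ on $Z_t$ that takes values in $(\theta-\frac\pi2,\theta+\frac\pi2)$ on $P_t$. Define
$$I(t,\theta)=\{\xi\in\mathbb R:\ \gamma(\xi)\in Z_t,\ \ \alpha(\xi)=\arg_{t,\theta}\gamma(\xi)\}.$$
This set contains exactly one parameter of each foot of a $t$-bridge, and
$$I(t,\theta+2\pi)=I(t,\theta)+\ell.\tag{4}$$

*Claim.* Let $v,v'\in\mathcal C$ have arguments $\theta<\theta'<\theta+\pi$, and suppose $e\cdot v\le-2\varepsilon$ and $e\cdot v'\le-2\varepsilon$. Then there is $\xi_0$ with $\gamma(\xi_0)=w_e$ and
$$I(v,\theta)\cup I(v',\theta')\subset(\xi_0,\xi_0+\ell).\tag{5}$$

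To see this, take a distant point on the bisector of $v$ and $v'$. It lies in $P_v\cap P_{v'}$. Let $\operatorname{Arg}$ be the branch on $\mathbb R^2\setminus\Sigma_e$ with value $(\theta+\theta')/2$ at that point. It restricts to $\arg_{v,\theta}$ on $Z_v$ and to $\arg_{v',\theta'}$ on $Z_{v'}$. On each open interval between consecutive parameters of $w_e$, the function $\alpha-\operatorname{Arg}\circ\gamma$ is a constant in $2\pi\mathbb Z$. This constant increases by $2\pi$ from one interval to the next, so it vanishes on exactly one interval. This proves the claim.

Put $a(t,\theta)=\inf I(t,\theta)$ and $b(t,\theta)=\sup I(t,\theta)$.

Fix a triad $(t,s)$ with arguments $\theta<\phi<\theta+\pi$. By (B), the claim applies to each consecutive pair in the list
$$I(t,\theta),\quad I(s,\phi),\quad I(-t,\theta+\pi),\quad I(-s,\phi+\pi).$$
So the union of these four sets has diameter at most $3\ell$. The common foot from Step 1 has only one parameter in the interval (5). Therefore the first two sets intersect, and
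$$a(s,\phi)\le b(t,\theta).\tag{6}$$

**Step 3: the opposite contacts are separated.** We show that
$$a(-s,\phi+\pi)\ge b(-t,\theta+\pi)+\varepsilon.\tag{7}$$
Put $v=-t$ and $v'=-s$. Take $e$ and $\xi_0$ as in (5) for the last two sets of the list. Let $\xi\in I(v,\theta+\pi)$ and $\xi'\in I(v',\phi+\pi)$. Use coordinates $z=z_1v+z_2v'$, and put $m_i=\max_Kz_i$.

Form a polygonal path $\Gamma$ as follows. Start at $\gamma(\xi)$ and follow a $v$-bridge. Continue in $\Omega+v$ to a point with $z_1>m_1$. Finish along the ray in direction $v$. Form $\Gamma'$ in the same way from $\gamma(\xi')$, using $v'$ and a point with $z_2>m_2$. Each path meets $Q$ only at its starting point.

The paths $R_e$, $\Gamma$ and $\Gamma'$ are pairwise disjoint, for the following reasons.

* By (3), and since $e\cdot v<0$ and $e\cdot v'<0$, both $\Gamma$ and $\Gamma'$ lie in $\{e\cdot z<e\cdot w_e\}$. So they miss $R_e$.
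* We have $\Gamma\subset\{z_2\le m_2\}$ and $\Gamma'\subset\{z_1\le m_1\}$. So each misses the final ray of the other.
* The sets $\Omega+v$ and $\Omega+v'$ are disjoint, because $s-t\in S^*$.
* If the bridge of $\Gamma$ met $\Omega+v'$ or the bridge of $\Gamma'$, then $\gamma(\xi)$ would violate (A). The same holds with the roles exchanged.

The directions $e,v,v'$ are in counterclockwise order, since $v\wedge v'>0$ and $e$ is outside the cone spanned by $v,v'$. By (T4), the points $w_e,\gamma(\xi),\gamma(\xi')$ are in counterclockwise order on $\partial Q$. By (5), this means $\xi<\xi'$.

Finally, $|\gamma(\xi)-\gamma(\xi')|\ge\varepsilon$, since otherwise $\gamma(\xi)$ would violate (A). Hence $\xi'-\xi\ge\varepsilon$, which proves (7).

**Step 4: the contradiction.** For $t\in\mathcal C$ with argument $\theta$, define
$$f(t)=a(-t,\theta+\pi)-a(t,\theta)-\tfrac\ell2,\qquad g(t)=b(-t,\theta+\pi)-b(t,\theta)-\tfrac\ell2 .$$
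By (4), these do not depend on the choice of $\theta$, and they are odd: $f(-t)=-f(t)$ and $g(-t)=-g(t)$. They are bounded, by Lemma 6 and the diameter bound in Step 2. By (6) and (7),
$$f(s)\ge g(t)+\varepsilon\qquad\text{for every triad }(t,s).$$
Every element of $\mathcal C$ is the first entry of a triad, so $\sup f\ge\sup g+\varepsilon$. Every element is also a second entry, so $\inf f\ge\inf g+\varepsilon$. By oddness, $\sup f+\inf f=\sup g+\inf g=0$. Adding the two inequalities gives $0\ge2\varepsilon$, a contradiction. ∎

## 5. The lattice tiling

Let $(t,s)$ be given by Proposition 7, and put $L=\mathbb Zt+\mathbb Zs$. The curve $\Theta$ below is an approximate form of the pseudo-hexagon of Beauquier and Nivat [BN].

**Proposition 8.** *If $z\notin\partial\Omega+L$, then exactly one point of $z+L$ lies in $\Omega$.*

*Proof.* Choose $x\in C_t\cap C_s$ and $y\in C_{-t}\cap C_{-s}$. The six points $x,\ x-t,\ x-s,\ y,\ y+t,\ y+s$ lie in $K$. Hence
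$$y+t,\ x\in C_t,\qquad x,\ y+s\in C_s,\qquad y+s,\ x-t\in C_{s-t}.$$
These three sets are connected, by Lemma 5. So, for any $\rho>0$, there are polygonal paths
$$\beta_1:\ y+t\to x,\qquad\beta_2:\ x\to y+s,\qquad\beta_3:\ y+s\to x-t$$
in the $\rho$-neighbourhoods of $C_t$, $C_s$ and $C_{s-t}$ respectively.

Let $\Theta$ consist of $\beta_1,\beta_2,\beta_3$, followed by the reverses of $\beta_1-t$, $\beta_2-s$ and $\beta_3-(s-t)$. The last three paths run
$$x-t\to y\to x-s\to y+t,$$
so $\Theta$ is closed. Since $C_v-v=C_{-v}\subset\partial\Omega$ for $v\in S^*$, all of $\Theta$ lies in the $\rho$-neighbourhood of $\partial\Omega$.

Let $w$ be the winding number function of $\Theta$, and put $W(p)=\sum_{l\in L}w(p+l)$. We claim that
$$W(p)=1\qquad\text{for all }p\notin\Theta+L.\tag{8}$$

Let $\psi\in C_c^\infty(\mathbb R^2)$ and let $\Psi$ be its $L$-periodization. By Green's formula,
$$\int W\,\partial_1\psi=\int w\,\partial_1\Psi=\oint_\Theta\Psi\,dp_2=0,$$
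because the six paths cancel in pairs modulo $L$. The same holds for $\partial_2$. So $W$ is constant almost everywhere. It is locally constant off the closed null set $\Theta+L$, so it is constant there.

With $h=x-y$, the integral of $W$ over a fundamental parallelogram is
$$\int w=\frac12\oint_\Theta p\wedge dp=\frac12\Big[t\wedge(h-t)+s\wedge(s-h)+(s-t)\wedge(h-t-s)\Big]=t\wedge s .$$
This is the area of the parallelogram, which proves (8).

Now fix $z\notin\partial\Omega+L$. Take a closed disc $D$ containing the $1$-neighbourhood of $K$. Each of the finitely many points of $(z+L)\cap D$ lies in $\Omega$ or outside $K$. Join those in $\Omega$ to one another by paths in $\Omega$. Join each of the others to the exterior of $D$ by a path in $\mathbb R^2\setminus K$, using Lemma 5.

These points and paths form a compact set disjoint from $\partial\Omega$. Choose $\rho<1$ so small that $\Theta$ misses this set. Then $w$ takes a single integer value $k$ on $(z+L)\cap\Omega$, and vanishes on the rest of $z+L$. By (8),
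$$k\cdot\#\big((z+L)\cap\Omega\big)=1 .$$
So the cardinality is $1$. ∎

**Proof of Theorem 1.** Assume (1) or (2). Then $|\partial\Omega|=0$. For spectral sets this is [LM, Theorem 3.6], which states that the boundary of a bounded open spectral set has measure zero. For tiles, take a tiling containing $\Omega$ itself, and note that $\partial\Omega$ misses every open tile.

Theorem 2 and Propositions 7 and 8 now give $\sum_{l\in L}1_\Omega(z+l)=1$ for almost every $z$. This is (3). Fuglede's lattice theorem gives (3)⇔(4). The implications (3)⇒(2) and (4)⇒(1) are trivial. ∎

## 6. Connected counterexamples in dimension three

As in [GK], we connect the pieces of a known counterexample. We avoid raising the dimension by using thin tubes together with the following stability property. Its proof uses weak limits of spectra, as in [GL2].

**Lemma 9.** *Let $E\subset\mathbb R^3$ be a finite union of closed unit cubes. Let $E_n$ be uniformly bounded measurable sets with $|E_n\triangle E|\to0$. If infinitely many $E_n$ are tiles, then so is $E$. If infinitely many are spectral, then so is $E$.*

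*Proof.* Let $T_n$ be tiling sets. For large $n$ and $|t|\le\frac12$ we have $|E_n\cap(E_n+t)|>0$, so the $T_n$ are uniformly separated. Along a subsequence, their counting measures $\delta_{T_n}$ converge vaguely to the counting measure of a separated set $T$. Passing to the distributional limit in $1_{E_n}*\delta_{T_n}=1$ gives $1_E*\delta_T=1$.

Let $\Lambda_n$ be spectra. They are uniformly separated, since the functions $\widehat{1_{E_n}}$ have no zeros in a fixed ball about $0$. Along a subsequence they converge in the same sense to a separated set $\Lambda$. As $\widehat{1_{E_n}}\to\widehat{1_E}$ uniformly, the system $\{e_\lambda\}_{\lambda\in\Lambda}$ is orthogonal on $E$.

For $f\in C_c^\infty(\operatorname{int}E)$, Parseval's identity gives
$$\sum_{\lambda\in\Lambda_n}\big|\widehat{f1_{E_n}}(\lambda)\big|^2=|E_n|\,\|f1_{E_n}\|_2^2 .$$
By uniform separation, the Plancherel–Pólya inequality $\sum_{\Lambda_n}|\widehat g(\lambda)|^2\le C\|g\|_2^2$ holds for $g$ supported in a fixed ball, with $C$ independent of $n$. So we may replace $f1_{E_n}$ by $f$, with an error tending to $0$. The rapid decay of $\widehat f$ then gives $\sum_\Lambda|\widehat f(\lambda)|^2=|E|\,\|f\|_2^2$. Such $f$ are dense in $L^2(E)$, so the system is complete. ∎

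**Proof of Theorem 3.** Taking the product with an interval changes neither spectrality nor the tiling property [GL1]. So we may assume $d=3$. There are finite sets $A\subset\mathbb Z^3$ of each of the following two kinds, where $E=A+[0,1]^3$.

* **(i)** [KM] For some finite $\Lambda_0\subset[0,1)^3$, the vectors $(e_\lambda(a))_{a\in A}$, $\lambda\in\Lambda_0$, form an orthogonal basis of $\mathbb C^A$, but $E$ is not a tile.
* **(ii)** [FMM] $A$ tiles $\mathbb Z^3$, but $E$ is not spectral.

Fix such a set $A$, with $0\in A$. Choose a polygonal arc $\Gamma$ with one vertex in each open cube $a+(0,1)^3$, $a\in A$. Since we are in three dimensions, a generic choice of vertices makes the translates $\Gamma+k$, $k\in\mathbb Z^3$, pairwise disjoint simple arcs. It also makes them miss the edges of the cubical grid and cross its faces transversally.

Let $N_n$ be thin closed polyhedral tubes (regular neighbourhoods) shrinking to $\Gamma$, each with pairwise disjoint integer translates. Put
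$$P_n=\overline{[0,1]^3\setminus(N_n+\mathbb Z^3)},\qquad D_n=P_n\cup N_n,\qquad E_n=D_n+A .$$
Then $D_n$ tiles by $\mathbb Z^3$, the sets $E_n$ are uniformly bounded, and $|E_n\triangle E|\to0$.

The set $P_n$ is a cube from which finitely many disjoint thin tunnels have been removed. Its interior is connected, because finitely many polygonal arcs do not disconnect an open cube in $\mathbb R^3$. For each $a\in A$, the piece $P_n+a$ shares a two-dimensional piece of boundary with $N_n$, since $\Gamma$ passes through the cube at $a$. It also shares one with $N_n+a$, since $\Gamma$ passes through the cube at $0$. Hence $\operatorname{int}E_n$ is connected.

In case (i), identify $L^2(E_n)$ with $L^2(D_n)\otimes\mathbb C^A$. For $\lambda\in\Lambda_0$ and $k\in\mathbb Z^3$, the function $e_{\lambda+k}$ becomes $e_{\lambda+k}\otimes(e_\lambda(a))_{a\in A}$. Each coset $\lambda+\mathbb Z^3$ is a spectrum of $D_n$. So $\Lambda_0+\mathbb Z^3$ is a spectrum of $E_n$. By Lemma 9, $E_n$ is not a tile for large $n$.

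In case (ii), a tiling complement of $A$ in $\mathbb Z^3$ is a tiling set for $E_n$. By Lemma 9, $E_n$ is not spectral for large $n$.

In both cases $\operatorname{int}E_n$ differs from $E_n$ by a null set, and is the required domain. ∎
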